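\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[a4paper,margin=2.2cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
{\theoremstyle{remark}\newtheorem{remark}{Remark}}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Feynman Graph Cocycles and the Top Cohomology of $\Out(F_n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct cocycles on the moduli space of metric graphs, resembling holomorphic Feynman integrands on $\C^2$, and evaluate them where a three-loop subgraph collapses. For odd $n$, we show that the top rational cohomology $H^{2n-3}(\Out(F_n);\Q)$ is at least as large as the space of cusp forms of weight $n-1$. For even $n\ge6$, we show that $H^{2n-4}(\Out(F_n);\Q)$ is at least as large as the space of modular forms of weight $n$. This disproves the stability conjecture of Church, Farb and Putman for $\Aut(F_n)$.
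\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Feynman graphs have long been a source of cohomology classes. Their Schwinger parameters are edge lengths, and the Schwinger spaces of all $n$-loop graphs fit together into the moduli space of metric graphs. By M. Culler and K. Vogtmann \cite{CV}, this space has the rational cohomology of $\Out(F_n)$, which vanishes above degree $2n-3$. M. Kontsevich \cite{K} identified this cohomology with the homology of a Lie algebra of symplectic derivations. An Euler characteristic computation of M. Borinsky and K. Vogtmann \cite{BV} shows that there is a great deal of it in odd degrees, but does not say in which degrees.

In this paper we study the two highest degrees. The following question is basic: does $H^{2n-3}(\Out(F_n);\Q)$ vanish for large $n$? For $\SL_n(\Z)$ and for mapping class groups, the rational cohomology does vanish in the virtual cohomological dimension \cite{LS,MSS}. T. Church, B. Farb and A. Putman \cite[Conjecture 12]{CFP} conjectured that, for each $i$, the group $H^{2n-2-i}(\Aut(F_n);\Q)$ is independent of $n$ for $n\gg i$. The only nonzero top degree class we know of is the one found by L. Bartholdi \cite{Ba} by computer, for $n=7$. In degree $2n-4$, S. Morita \cite{M} defined one class for each even $n$, which was shown to be nonzero for $n=4,6,8$ in \cite{M,CVm,Gr}. Further candidates, some built from modular forms, were proposed in \cite{CKV,CHKV}.

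We prove that the cohomology is unbounded in both degrees. Let $S_\kappa\subset M_\kappa$ be the spaces of cusp forms and modular forms of weight $\kappa$ for $\SL_2(\Z)$.

\begin{theorem}[See Theorem \ref{main}]
The map $H^k(\GL_n(\Z);\Q)\to H^k(\Out(F_n);\Q)$ has rank at least
\begin{enumerate}
\item $\dim S_{n-1}$, if $n\ge5$ is odd and $k=2n-3$;
\item $\dim M_n$, if $n\ge6$ is even and $k=2n-4$.
\end{enumerate}
\end{theorem}

To our knowledge, part (1) gives the first infinite family of top degree classes, and the first explicit infinite family of odd degree classes known to be nonzero.

\begin{theorem}[See Corollary \ref{cor}]
$H^{2n-3}(\Out(F_n);\Q)\ne0$ for $n=13$ and for all odd $n\ge17$. The dimension of $H^{2n-3}(\Aut(F_n);\Q)$ is unbounded, so the conjecture of Church, Farb and Putman is false for $i=1$.
\end{theorem}

The method resembles M. Wang's treatment of Feynman graph integrals on $\C^d$ \cite{W}. Following \cite{BGKWY}, he writes the integrand as the pull-back of a single top form along the map from Schwinger parameters to $d$ currents on the graph. He extends the currents to a compactification of Schwinger space, and computes anomalies on the faces where a subgraph collapses and the integral factorizes. Our cocycles are analogous to the case $d=2$, with a delta function supported on lattice directions in place of the Gaussian, and a sum over the lattice. The sum is locally finite, so his analytic estimates are not needed. On the face where a three-loop subgraph collapses, the resulting cocycle factorizes, and the three-loop factor is governed by Hecke operators.

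Several ingredients have a history.
\begin{itemize}
\item On $\GL_n(\Z)$, our cocycles are dual to generalized modular symbols in the sense of A. Ash and A. Borel \cite{AB}. Related constructions appear in \cite{BCG,AMP,BCGP}, and the Eisenstein cohomology of $\SL_3(\Z)$ is computed in \cite{BHHG}. What is new here is the nonvanishing on $\Out(F_n)$.
\item The subgroup on which we detect the classes is an instance of the gluing construction of \cite{CHKV}.
\item The comparison of $\Out(F_3)$ with $\GL_3(\Z)$, and the appearance of cusp forms in the twisted cohomology of $\Out(F_3)$, are due to J. Conant \cite{C}; see also \cite{Bk}. We prove the statements we use.
\item We recall an announcement, by A. Kupers, J. Miller and P. Patzt, that all Morita classes are nonzero, but have not been able to confirm the reference. We therefore claim no priority for mere nonvanishing in degree $2n-4$. The point of part (2) is the growth.
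\end{itemize}

\medskip
\noindent\textbf{Conventions}
\begin{enumerate}
\item Coefficients are complex unless stated otherwise. This does not affect ranks. We put $\sigma_j(d)=\sum_{c\mid d}c^j$.
\item For a function $f$, we write $\delta[f]=\delta(f)\,df$. If $(f_1,\dots,f_r)$ is a submersion along its zero set, then $\delta[f_1]\wedge\dots\wedge\delta[f_r]$ is the pull-back of the top form $\delta(x)\,d^rx$. It is closed, and depends only on the zero set and its co-orientation.
\item Forms are allowed to be distribution-valued. If a discrete group $G$ acts properly on a contractible manifold $U$, and $V$ is a finite dimensional representation, then the invariant $V$-valued forms on $U$ compute $H^*(G;V)$. Restriction to a subgroup may be computed on any contractible open set preserved by that subgroup.
\end{enumerate}

\section{Feynman graph cocycles.}

\subsection{Schwinger spaces and period matrices.}

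Let $X_n$ be the cone of positive definite quadratic forms on $\R^n$. It is contractible, and $\GL_n(\Z)$ acts properly on it.

Let $\Gamma$ be a connected graph with edge set $\Gamma_1$, and identify $H_1(\Gamma;\Z)$ with $\Z^n$. A point $t$ of the Schwinger space $(0,\infty)^{\Gamma_1}$ defines the period matrix
\[
Q_t(x,x')=\sum_{e\in\Gamma_1}t_e\,x_e\,x'_e,\qquad x,x'\in H_1(\Gamma;\R).
\]
Outer space $CV_n$ is the union of the Schwinger spaces of all marked $n$-loop graphs whose vertices have valence at least three. It is contractible, and $\Out(F_n)$ acts properly on it \cite{CV}. The period map $t\mapsto Q_t$ is equivariant for $\Out(F_n)\to\GL_n(\Z)$, so it induces the natural map on cohomology.

A covector $w\in H^1(\Gamma;\R)$, viewed as an electromotive force, drives the current $y=Q_t^{-1}w$ through the graph.

\subsection{The cocycles.}

\begin{definition}
A \textbf{frame} consists of two vectors $v_1,v_2\in\Z^n$ and two covectors $w_1,w_2\in(\Z^n)^*$ such that the matrix $T=(w_i(v_j))$ has positive determinant. We regard them as maps $v:\R^2\to\R^n$ and $w:\R^n\to\R^2$, so that $T=wv$. Choose a basis $\omega_1,\dots,\omega_{n-2}$ of $\ker w$, and define forms on $X_n$ by
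\[
\theta_{v,w}=\bigwedge_{a=1}^{n-2}\delta[Q(v_1,\omega_a)]\wedge\delta[Q(v_2,\omega_a)],
\qquad
\psi_{v,w}=\delta[Q(v_1,v_2)]\wedge\theta_{v,w}.
\]
\end{definition}

The functions in brackets are distinct entries of the matrix of $Q$ in the basis $(v_1,v_2,\omega_1,\dots,\omega_{n-2})$. Hence $\theta_{v,w}$ and $\psi_{v,w}$ are closed forms, of degrees $2n-4$ and $2n-3$. A change of the basis $(\omega_a)$ has a square as its Jacobian, so it does not change these forms. A change of the basis $(v_1,v_2)$ by a matrix $g$ multiplies $\theta_{v,w}$ by $(\operatorname{sign}\det g)^{n}$.

If $T$ is diagonal with positive entries, then $\psi_{v,w}$ is supported where each current $Q^{-1}w_i$ is a positive multiple of the integer flow $v_i$.

\begin{definition}
Let $d\ge1$. There are two types of \textbf{datum of index $d$} in rank $n$.
\begin{enumerate}
\item A datum $D$ of type I is a frame with $T=\operatorname{diag}(1,d)$. We put $\Omega_D=\psi_{v,w}$. Its \textbf{projectors} are $v_1w_1$ and $v_2w_2/d$.
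\item A datum $D$ of type II consists of a rank two direct summand $P\subset\Z^n$ and a rank two subgroup $R\subset(\Z^n)^*$ whose pairing has determinant $\pm d$. We choose bases $v$ of $P$ and $w$ of $R$ with $\det T=d$, and put $\Omega_D=\theta_{v,w}$. Its \textbf{projector} is $vT^{-1}w$.
\end{enumerate}
\end{definition}

In both cases $d\pi$ is an integer matrix for each projector $\pi$ of $D$. A point $Q$ lies in the support of $\Omega_D$ exactly when all projectors of $D$ are self-adjoint for $Q$.

From now on $n\ge5$, and we put
\[
m=n-3,\qquad V=\Sym^m\big(\Lambda^2(\C^3)^*\big).
\]
We use data of type I if $n$ is odd, and of type II if $n$ is even. The same type is used in rank $3$.

\begin{definition}
The \textbf{Feynman graph cocycle} of index $d$ and its \textbf{three-loop factor} are
\[
\Theta_d=\sum_{D\text{ of rank }n}\Omega_D,
\qquad
\alpha_d=\sum_{D\text{ of rank }3}\Omega_D\otimes(w_1\wedge w_2)^m,
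\]
where the sums run over all data of index $d$.
\end{definition}

For type II the summands do not depend on the bases. Indeed, reversing the orientations of both $P$ and $R$ multiplies the first summand by $(-1)^n=1$, and the second by $(-1)^{3+m}=1$.

\begin{proposition}\label{finite}
Both sums are locally finite. They define classes
\[
\Theta_d\in H^{2m+p}(\GL_n(\Z)),\qquad \alpha_d\in H^p(\GL_3(\Z);V),
\]
where $p=3$ for odd $n$, and $p=2$ for even $n$.
\end{proposition}

\begin{proof}
A projector which is self-adjoint for $Q$ has operator norm at most $1$ for $Q$. As $Q$ ranges over a compact set, the integer matrices $d\pi$ therefore range over a finite set. Only finitely many data of index $d$ have given projectors. This proves local finiteness. The summands are closed, and the group permutes them.
\end{proof}

We prove that many of the $\Theta_d$ remain independent on $\Out(F_n)$ in three steps:
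\begin{enumerate}
\item We show that $\Theta_d$ factorizes through $\alpha_d$ when a three-loop subgraph collapses.
\item We bound the span of the $\alpha_d$ from below, by collapsing one further loop.
\item We show that the factorized classes survive the pull-back to $\Out(F_n)$.
\end{enumerate}

\section{Collapsing subgraphs and factorization.}

\subsection{The boundary face.}

Write $\Z^n=K\oplus\Z^{n-r}$, where $K=\Z^r$. Every $Q\in X_n$ has a unique expression
\begin{equation}\label{coord}
Q(x+z)=Q_K(x+uz)+\bar Q(z),\qquad x\in\R^r,\quad z\in\R^{n-r},
\end{equation}
with $Q_K\in X_r$, $\bar Q\in X_{n-r}$ and $u\in\Hom(\R^{n-r},\R^r)$. Let $\lambda(\bar Q)$ be the length of a shortest nonzero vector of $\Z^{n-r}$.

\begin{definition}
The \textbf{collapsing region} $U_K(d)\subset X_n$ is the set of $Q$ for which $K\otimes\R$ is spanned by vectors $x\in K$ with $d\,|x|_Q<\lambda(\bar Q)$.
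\end{definition}

This set is open and is preserved by the stabilizer of $K$. Once $u$, $\bar Q$ and the ray through $Q_K$ are fixed, the condition is an upper bound on the scale of $Q_K$. So $U_K(d)$ is contractible.

These coordinates describe a boundary face of Wang's compactified Schwinger space. Let $\Gamma'$ be a three-loop metric graph with points $p_a,q_a$, for $1\le a\le m$. Form $\Gamma$ by adding an edge $e_a$ of length $\ell_a$ from $q_a$ to $p_a$, and by multiplying all lengths in $\Gamma'$ by $\rho$. Choose a path $\gamma_a$ from $p_a$ to $q_a$ in $\Gamma'$, and put $K=H_1(\Gamma';\Z)$ and $z_a=e_a+\gamma_a$. Let $y_a$ be the unit electric current from $p_a$ to $q_a$ in $\Gamma'$. It is given by the Green's operator $d_{\Gamma'}^{-1}$ of \cite{W}.

\begin{proposition}\label{face}
The period matrix of $\Gamma$ has coordinates
\[
Q_K=\rho\,Q_{\Gamma'},\qquad u(z_a)=\gamma_a-y_a,\qquad
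\bar Q(z_a,z_b)=\ell_a\delta_{ab}+\rho\,\langle y_a,y_b\rangle_{\Gamma'}.
\]
In particular, it lies in $U_K(d)$ for small $\rho$.
\end{proposition}

\begin{proof}
The current $y_a$ has the same boundary as $\gamma_a$ and is orthogonal to all cycles of $\Gamma'$. So $\gamma_a=(\gamma_a-y_a)+y_a$ is an orthogonal decomposition, and the first term is a cycle. Substituting it in the definition of $Q_t$ gives \eqref{coord}.
\end{proof}

When $p_a$ or $q_a$ travels around a loop of $\Gamma'$, the vector $u(z_a)$ changes by the class of that loop, up to sign. The monodromy of this face thus lies in
\[
\mathcal P=N\rtimes\GL_3(\Z)\subset\GL_n(\Z),\qquad N=\Hom(\Z^m,\Z^3).
\]
We will compute the restriction of $\Theta_d$ to $\mathcal P$.

\subsection{Two lemmas.}

\begin{lemma}\label{collapse}
Let $Q\in U_K(d)$. Let $\pi$ be a projector which is self-adjoint for $Q$, with $d\pi$ integral. Then $\pi$ preserves $K\otimes\R$, and the induced projector $\bar\pi$ of $\R^{n-r}$ is self-adjoint for $\bar Q$.
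\end{lemma}

\begin{proof}
Let $x\in K$ satisfy $d\,|x|_Q<\lambda(\bar Q)$. Then $d\pi(x)$ is a lattice vector of length less than $\lambda(\bar Q)$. By \eqref{coord}, every lattice vector outside $K$ has length at least $\lambda(\bar Q)$. Hence $d\pi(x)\in K$. Such vectors $x$ span $K\otimes\R$, so $\pi$ preserves this space. Being self-adjoint, $\pi$ also preserves its orthogonal complement, on which $Q$ is $\bar Q$.
\end{proof}

Now let $r=3$. For an open ball $B\subset X_m$, let $U$ be the part of $U_K(d)$ where $\bar Q\in B$. It is contractible and $\mathcal P$-invariant. The group $N_\R=N\otimes\R$ acts on $U$ by translating $u$.

\begin{lemma}\label{average}
Averaging over $N_\R/N$ induces the identity on the cohomology of $\mathcal P$-invariant forms on $U$.
\end{lemma}

\begin{proof}
The space $U/N$ is a torus bundle over $Y=U/N_\R$. The $\mathcal P$-invariant forms, and those which are also translation invariant, define two complexes of fine sheaves on $Y/\GL_3(\Z)$. The inclusion of the second in the first is a quasi-isomorphism on stalks, because constant forms compute the cohomology of a torus. So it is a quasi-isomorphism on global sections. Averaging is a chain map and a left inverse of this inclusion.
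\end{proof}

\subsection{Factorization.}

Let $z_1,\dots,z_m$ be the basis of $\Z^m$, and put $u_a=u(z_a)$. The formula
\begin{equation}\label{beta}
\beta\big((w_1\wedge w_2)^m\big)=\bigwedge_{a=1}^m w_1(du_a)\wedge w_2(du_a)
\end{equation}
defines a smooth, closed, $\mathcal P$-invariant form with values in $V^*$. Hence it defines a class $\beta\in H^{2m}(\mathcal P;V^*)$.

\begin{proposition}\label{factor}
We have $\Theta_d|_{\mathcal P}=\alpha_d\cup\beta$. Here $\alpha_d$ is pulled back along $\mathcal P\to\GL_3(\Z)$, and $V$ is paired with $V^*$.
\end{proposition}

\begin{proof}
Consider the projectors $\bar\pi\ne0,1$ of $\R^m$ with $d\bar\pi$ integral. Each is self-adjoint only on a proper linear section of $X_m$. As in Proposition \ref{finite}, these sections form a locally finite family. Choose the ball $B$ disjoint from all of them.

Suppose that the support of $\Omega_D$ meets $U$, and let $\pi$ be a projector of $D$. For type I, $\pi$ has rank $1$ and $m\ge2$. For type II, $\pi$ has rank $2$ and $m\ge3$. So $\bar\pi\ne1$. By Lemma \ref{collapse} and the choice of $B$, we get $\bar\pi=0$. Thus $v_1,v_2\in K$.

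Such a datum is the same as a rank three datum $D'=(v,w')$, where $w'=w|_K$, together with arbitrary vectors $b_a=w(z_a)\in\Z^2$. Let $\omega$ span $\ker w'$. A basis of $\ker w$ consists of $\omega$ and the vectors
\[
\omega_a=z_a-vT^{-1}b_a,\qquad 1\le a\le m.
\]
Write $u_a=vT^{-1}w'(u_a)+c_a\omega$. By \eqref{coord},
\[
Q(v_i,\omega_a)=Q_K\big(v_i,\,vT^{-1}(w'(u_a)-b_a)\big)+c_a\,Q_K(v_i,\omega).
\]
The last term is a multiple of one of the defining functions of $\Omega_{D'}$. The first term, for $i=1,2$, is obtained from $w'(u_a)-b_a$ by applying the matrix $(Q_K(v_i,v_j))\,T^{-1}$, which has positive determinant. Therefore
\[
\Omega_D=\Omega_{D'}\wedge\bigwedge_{a=1}^m\delta[w'_1(u_a)-b_{a,1}]\wedge\delta[w'_2(u_a)-b_{a,2}].
\]
Now sum over all $b_a$. The second factor becomes the pull-back of the delta form at the origin along the surjective homomorphism
\[
N_\R/N\longrightarrow(\R/\Z)^{2m},\qquad u\longmapsto(w'(u_a))_a.
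\]
Its average over translations is the pull-back of the volume form, which is $\beta((w'_1\wedge w'_2)^m)$. Summing over $D'$ and applying Lemma \ref{average} proves the claim.
\end{proof}

\section{The three-loop factor and modular forms.}

\subsection{Hecke operators in rank two.}

Let $j\ge2$ be even, and put $\kappa=j+2$. On $X_2$ consider the locally finite sum
\[
C_d=\sum_{\substack{s,s'\in\Z^2\\ \det(s,s')=d}}\delta[Q(s,s')]\otimes s^j .
\]
It defines a class in $H^1(\SL_2(\Z);\Sym^j\C^2)$. The substitution $(s,s')\mapsto(s',-s)$ shows that
\begin{equation}\label{swap}
\sum_{\det(s,s')=d}\delta[Q(s,s')]\otimes s'^{\,j}=-C_d .
\end{equation}

\begin{lemma}\label{hecke}
The classes $C_d$ span a space of dimension at least $\dim M_\kappa$. The classes $C_d-\sigma_{\kappa-1}(d)\,C_1$ span a space of dimension at least $\dim S_\kappa$.
\end{lemma}

\begin{proof}
Identify $X_2/\R_{>0}$ with the upper half plane by $Q_\tau(x)=|x_1-\tau x_2|^2/\operatorname{Im}\tau$. The support of $\delta[Q(s,s')]$ is the geodesic joining the cusps defined by $s$ and $s'$. We construct linear functionals on cohomology whose values on $C_d$ are Hecke eigenvalues.

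First, apply the functional $s^j\mapsto s_2^{\,j}$ to the coefficients, and integrate over a closed horocycle at height greater than $d$. Only geodesics with $s_2=0$ or $s'_2=0$ meet the horocycle, and the former contribute zero. For the latter, $s'=(a,0)$ and $s=(b,c)$ with $ac=-d$, and
\[
Q_\tau(s,s')=\frac{ab+d\operatorname{Re}\tau}{\operatorname{Im}\tau}.
\]
These geodesics all have the same co-orientation, and $|c|$ values of $b$ occur in one period. The value on $C_d$ is therefore $2\sigma_{\kappa-1}(d)$.

Next, let $f=\sum a_f(r)q^r\in S_\kappa$ be a normalized eigenform. The form
\[
\eta_f=f(\tau)\,(\tau e_1+e_2)^j\,d\tau
\]
is closed and invariant. It has a rapidly decreasing primitive near the cusp. Subtracting the differential of a cut-off of this primitive makes $\eta_f$ compactly supported modulo $\SL_2(\Z)$, and does not change its integrals between cusps. So pairing with $\eta_f$ is a functional on $H^1$. Here the coefficients are paired by $\langle s^j,x^j\rangle=\det(s,x)^j$.

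The $\SL_2(\Z)$-orbits of pairs $(s,s')$ are represented by $s=(a,0)$ and $s'=(b,c)$, with $a,c>0$, $ac=d$ and $0\le b<c$. The corresponding geodesics are the lines $\operatorname{Re}\tau=b/c$, all with the same co-orientation. Up to a nonzero constant independent of $d$, the pairing of $C_d$ with $\eta_f$ is thus
\[
\sum_{ac=d}a^{\kappa-2}\sum_{b=0}^{c-1}\int_{b/c}^{i\infty}f(\tau)\,d\tau
=\int_0^{i\infty}(T_df)(\tau)\,d\tau
=\frac{i}{2\pi}\,L(f,1)\,a_f(d).
\]
The first equality follows from
\[
(T_df)(\tau)=d^{\kappa-1}\sum_{ac=d}c^{-\kappa}\sum_{b=0}^{c-1}f\Big(\frac{a\tau+b}{c}\Big).
\]
By the functional equation, $L(f,1)$ is a nonzero multiple of $L(f,\kappa-1)$. This value is given by an absolutely convergent Euler product, so it is nonzero.

The sequences $d\mapsto\sigma_{\kappa-1}(d)$ and $d\mapsto a_f(d)$ are the nonconstant Fourier coefficients of a basis of $M_\kappa$. They are therefore linearly independent, which proves the first claim. The sequences $d\mapsto a_f(d)-\sigma_{\kappa-1}(d)$ are then independent as well, which proves the second.
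\end{proof}

\subsection{Collapsing one loop in rank three.}

\begin{proposition}\label{three}
The classes $\alpha_d$ span a space of dimension at least $\dim S_{n-1}$ if $n$ is odd, and at least $\dim M_n$ if $n$ is even.
\end{proposition}

\begin{proof}
It suffices to prove this after restriction to $\SL_3(\Z)$. We identify $\Lambda^2(\Z^3)^*$ with $\Z^3$, by sending $w_1\wedge w_2$ to the vector $\xi$ with $w_1\wedge w_2=\det(\xi,\cdot,\cdot)$. Then $V=\Sym^m\C^3$.

Let $(e_0,e_1,e_2)$ be the standard basis, and let $K=\Z e_0$. The coordinates \eqref{coord} read
\[
Q(xe_0+z)=h\,(x+u(z))^2+\bar Q(z),\qquad h>0,\quad u\in(\R^2)^* .
\]
We restrict our classes to the subgroup $\Z^2\rtimes\SL_2(\Z)$ fixing $e_0$, and compute on $U_K(d)$. We also project the coefficients to $\Sym^m(\C^3/\C e_0)=\Sym^m\C^2$. The image $\bar\xi$ of $\xi$ in $\Z^2$ is determined by
\begin{equation}\label{xi}
\det(\cdot,\bar\xi)=w_1(e_0)\,w_2-w_2(e_0)\,w_1 .
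\end{equation}
Finally, we use integration over the torus $(\R^2)^*/(\Z^2)^*$ of the variable $u$. It commutes with the differential and with $\SL_2(\Z)$. The induced maps on cohomology do not depend on $d$.

\medskip
\emph{Odd $n$.} Suppose that the support of $\Omega_D$ meets $U_K(d)$. By Lemma \ref{collapse}, for each $i$ either $w_i(e_0)=0$ or $v_i\in K$. If $w_1(e_0)=w_2(e_0)=0$, then $\bar\xi=0$ by \eqref{xi}. Two cases remain. In both of them, $\varepsilon=\pm1$ and $b\in(\Z^2)^*$.

\emph{Case $v_1\in K$.} The data are
\[
v_1=\varepsilon e_0,\quad w_1=\varepsilon(e_0^*+b),\quad v_2=s-b(s)e_0,\quad w_2=\det(\cdot,s'),
\]
with $\det(s,s')=d$. Here $\bar\xi=\varepsilon s'$, and $\ker w$ is spanned by $\omega=s'-b(s')e_0$. Put $\tilde u=u-b$. The defining functions $Q(v_1,v_2)$, $Q(v_1,\omega)$, $Q(v_2,\omega)$ of $\Omega_D$ are
\[
\varepsilon h\,\tilde u(s),\qquad \varepsilon h\,\tilde u(s'),\qquad \bar Q(s,s')+h\,\tilde u(s)\tilde u(s').
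\]
Hence
\[
\Omega_D=\delta[\tilde u(e_1)]\wedge\delta[\tilde u(e_2)]\wedge\delta[\bar Q(s,s')].
\]
The points $u=b$ give a single point of the torus. Since $m$ is even, \eqref{swap} shows that this case contributes $-2C_d$, with $j=m$.

\emph{Case $v_2\in K$.} The data are
\[
v_2=\varepsilon\tfrac dc\,e_0,\quad w_2=\varepsilon(ce_0^*+b),\quad v_1=s-\tfrac{b(s)}{c}\,e_0,\quad w_1=\det(\cdot,s'),
\]
where $c$ is a positive divisor of $d$, $\det(s,s')=1$, and $c$ divides $b(s)$. Here $\bar\xi=-\varepsilon cs'$. Put $\tilde u=u-b/c$ and $\omega=s'-\frac{b(s')}{c}e_0$. The defining functions are now
\[
\varepsilon\tfrac dc\,h\,\tilde u(s),\qquad \bar Q(s,s')+h\,\tilde u(s)\tilde u(s'),\qquad \varepsilon\tfrac dc\,h\,\tilde u(s').
\]
Compared with the first case, the last two are exchanged, so the sign of $\Omega_D$ is reversed. The vector $s$ is primitive, so the allowed points $u=b/c$ give exactly $c$ points of the torus. This case contributes $2\sum_{c\mid d}c^{m+1}\,C_1$.

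Thus a linear map independent of $d$ sends $\alpha_d$ to $-2\,(C_d-\sigma_{m+1}(d)\,C_1)$. Lemma \ref{hecke}, with $\kappa=m+2=n-1$, gives the claim.

\medskip
\emph{Even $n$.} Let $\varphi\in(\Z^3)^*$ and $\xi\in\Z^3$ satisfy $\varphi(\xi)>0$. Choose a real basis $v_1,v_2$ of $\ker\varphi$ such that $\det(v_1,v_2,\cdot)$ is a positive multiple of $\varphi$, and put
\[
\theta_{\varphi,\xi}=\delta[Q(v_1,\xi)]\wedge\delta[Q(v_2,\xi)].
\]
Let $A_d$ be the sum of $\theta_{\varphi,\xi}\otimes\xi^m$ over all pairs with $\varphi(\xi)=d$. Let $A'_d$ be the same sum over pairs with $\varphi$ and $\xi$ both primitive.

An oriented datum $(P,R)$ determines a primitive covector $\varphi=\det(v_1,v_2,\cdot)$ and a vector $\xi$, with $\varphi(\xi)=\det T=d$. If $\xi$ is $c$ times a primitive vector, it arises from $\sigma_1(c)$ subgroups $R$. Consequently
\[
2\alpha_d=\sum_{c\mid d}\sigma_1(c)\,c^m A'_{d/c},
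\qquad
A_d=\sum_{cc'\mid d}c^m A'_{d/(cc')}.
\]
Both systems are triangular with ones on the diagonal. So the $\alpha_d$ and the $A_d$ have the same span.

Apply Lemma \ref{collapse} to the projector $\xi\varphi/d$. On $U_K(d)$, only terms with $\xi\in K$ or $\varphi(e_0)=0$ occur. The former have $\bar\xi=0$. For the latter, write $\xi=xe_0+s$ and $\varphi=\det(\cdot,s')$, where $x\in\Z$ and $\det(s,s')=d$. We may take $(v_1,v_2)=(e_0,-s')$, and then
\[
\theta_{\varphi,\xi}=-\delta[x+u(s)]\wedge\delta[\bar Q(s,s')].
\]
The form
\[
\nu=du(e_2)\otimes e_1-du(e_1)\otimes e_2
\]
is closed and invariant, and $du(s)\wedge\nu=du(e_1)\wedge du(e_2)\otimes s$. Hence the integral of $\sum_x\delta[x+u(s)]\wedge\nu$ over the torus equals $s$.

Now take the wedge product with $\nu$, multiply the coefficients into $\Sym^{m+1}\C^2$, and integrate over the torus. This linear map sends $A_d$ to $\pm C_d$, with $j=m+1$ and a sign independent of $d$. Lemma \ref{hecke}, with $\kappa=m+3=n$, gives the claim.
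\end{proof}

\section{Nonvanishing on $\Out(F_n)$.}

\subsection{Three-loop graphs.}

We use the classical reduction theory of ternary forms, due to Selling and Voronoi; see \cite{CS}. It states the following. The forms
\[
\sum_{0\le i<j\le3}t_{ij}(x_i-x_j)^2,\qquad t_{ij}\ge0,
\]
on $\R^4/\R(1,1,1,1)$ make up a simplicial cone. The $\GL_3(\Z)$-translates of this cone and of its faces form a fan which covers $X_3$ and is locally finite there.

If $x_0,\dots,x_3$ label the four faces of a tetrahedron, then the differences $x_i-x_j$ are the flows along its edges. So this cone is the image of the closed Schwinger space of $K_4$ under the period map.

\begin{lemma}\label{rank3}
Let $V$ be a finite dimensional representation of $\GL_3(\Z)$ on which $-1$ acts trivially. Then $H^*(\GL_3(\Z);V)\to H^*(\Out(F_3);V)$ is injective.
\end{lemma}

\begin{proof}
Let $M\subset CV_3$ be the set of marked metric graphs obtained from $K_4$ by contracting a forest, possibly empty. Five graphs occur: $K_4$, the graph $K_4/e$, two vertices joined by four edges, a theta graph with a loop at one vertex, and the rose.

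Let $\Gamma,\Gamma'$ be metric graphs in this list, and let $g:H_1(\Gamma;\Z)\to H_1(\Gamma';\Z)$ be an isometry. We claim that $g$ or $-g$ is induced by an isometry of graphs.

By the fan property, $g$ carries the face of $\Gamma$ to the face of $\Gamma'$. So it matches the edge functionals up to sign, and it preserves edge lengths. The five graphs are distinguished by the number of edges and by the linear relations among the edge functionals. Hence $\Gamma$ and $\Gamma'$ are the same graph. We check the five cases.
\begin{itemize}
\item For the rose, every signed permutation of the edges is realized.
\item For two vertices joined by four edges, there is a single relation, involving all the edges. So all signs agree, and every permutation is realized.
\item For the theta graph with a loop, the same argument applies to the three parallel edges, and the loop can be flipped independently.
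\item For $K_4/e$ and $K_4$, the three-term relations are the stars of the trivalent vertices. A permutation of the edges preserving these stars comes from a graph automorphism. If $g$ fixes every edge up to sign, then the sign is constant on each star, so $g=\pm1$.
\end{itemize}
This proves the claim.

It follows that the period map induces a bijection
\[
M/\Out(F_3)\longrightarrow X_3/\GL_3(\Z).
\]
By local finiteness, both spaces carry the quotient topology from the part of the cone lying in $X_3$. So this bijection is a homeomorphism. The claim also shows that the stabilizer of a point of $M$ surjects onto the stabilizer of its period matrix modulo $\pm1$.

For a proper action, equivariant cohomology with coefficients in $V$ is the cohomology of the quotient with coefficients in the sheaf whose stalks are the invariants of the stabilizers. These sheaves agree under our homeomorphism. Therefore the composite
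\[
H^*(\GL_3(\Z);V)\longrightarrow H^*(\Out(F_3);V)\longrightarrow H^*_{\Out(F_3)}(M;V)
\]
is an isomorphism, and the first map is injective.
\end{proof}

\subsection{The main theorem.}

\begin{theorem}\label{main}
The pull-backs of the classes $\Theta_d$ to $\Out(F_n)$ span a subspace of dimension at least
\begin{enumerate}
\item $\dim S_{n-1}$ in $H^{2n-3}(\Out(F_n))$, if $n\ge5$ is odd;
\item $\dim M_n$ in $H^{2n-4}(\Out(F_n))$, if $n\ge6$ is even.
\end{enumerate}
\end{theorem}

\begin{proof}
We restrict to the monodromy group of the face in Proposition \ref{face}. Write $F_n=F_3*\langle z_1,\dots,z_m\rangle$. Consider the group of automorphisms which restrict to an automorphism of $F_3$ and satisfy
\[
z_a\longmapsto g_a^{-1}z_ah_a,\qquad g_a,h_a\in F_3 .
\]
The conjugations by elements of $F_3$ form a normal subgroup. Let $G$ be the quotient. It maps to $\Out(F_n)$, and it is an extension
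\begin{equation}\label{ext}
1\longrightarrow F_3^{2m}\longrightarrow G\longrightarrow\Out(F_3)\longrightarrow1 .
\end{equation}
Abelianization maps this extension to $1\to N\to\mathcal P\to\GL_3(\Z)\to1$. On the kernels, the map is $(g_a,h_a)_a\mapsto([h_a]-[g_a])_a$.

The restriction of $\beta$ to $F_3^{2m}$ is an equivariant linear map
\[
\Phi:V\longrightarrow H^{2m}(F_3^{2m})=\big((\C^3)^*\big)^{\otimes2m}.
\]
Cup products of degree one classes vanish on a free group. So the $a$-th factor of \eqref{beta} restricts to
\[
\big(w_1(h_a)-w_1(g_a)\big)\cup\big(w_2(h_a)-w_2(g_a)\big)=-(w_1\otimes w_2-w_2\otimes w_1).
\]
Up to sign, $\Phi$ is therefore the standard inclusion of $\Sym^m(\Lambda^2)$ in the $2m$-th tensor power. In particular it has a $\GL_3$-equivariant left inverse.

Consider the Hochschild--Serre spectral sequence of \eqref{ext}. It vanishes above the row $2m$, so no differential enters that row, and
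\[
E_\infty^{p,2m}\subset E_2^{p,2m}=H^p\big(\Out(F_3);H^{2m}(F_3^{2m})\big).
\]
Let $\alpha\in H^p(\GL_3(\Z);V)$. The pull-back of $\alpha\cup\beta$ to $G$ has filtration at least $p$. By multiplicativity, its image in $E_\infty^{p,2m}$ is $\pm\Phi_*\alpha'$, where $\alpha'$ is the pull-back of $\alpha$ to $\Out(F_3)$. The map $\alpha\mapsto\alpha'$ is injective by Lemma \ref{rank3}, since $-1$ acts trivially on $V$. The map $\Phi_*$ is injective because $\Phi$ splits. Hence $\alpha\cup\beta$ is nonzero on $G$ whenever $\alpha\ne0$.

Now suppose that a finite sum $\sum c_d\Theta_d$ vanishes on $\Out(F_n)$. Then it vanishes on $G$. By Proposition \ref{factor}, its restriction to $G$ is $(\sum c_d\alpha_d)\cup\beta$. So $\sum c_d\alpha_d=0$. The span of the pulled back classes $\Theta_d$ is thus at least as large as the span of the $\alpha_d$, and Proposition \ref{three} completes the proof.
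\end{proof}

\subsection{Consequences.}

Let $\mathfrak h^+_\infty$ be the stable Lie algebra of positive degree symplectic derivations of the free Lie algebra. Kontsevich's theorem \cite{K} identifies the primitive part of $H_k(\mathfrak h^+_\infty)^{\mathrm{Sp}}$ in weight $2n-2$ with $H^{2n-2-k}(\Out(F_n);\Q)$.

\begin{corollary}\label{cor}
The following statements hold.
\begin{enumerate}
\item $H^{2n-3}(\Out(F_n);\Q)\ne0$ for $n=13$ and for all odd $n\ge17$.
\item The bounds of Theorem \ref{main} also hold for $\Aut(F_n)$. For $i=1$ and $i=2$, the dimension of $H^{2n-2-i}(\Aut(F_n);\Q)$ is unbounded in $n$. In particular, these groups do not stabilize.
\item The $\mathrm{Sp}$-invariant part of the abelianization of $\mathfrak h^+_\infty$ is infinite dimensional.
\end{enumerate}
\end{corollary}

\begin{proof}
For even $\kappa$, the space $S_\kappa$ is nonzero when $\kappa=12$ or $\kappa\ge16$, and $\dim S_\kappa\ge\lfloor\kappa/12\rfloor-1$. This gives (1). Together with Kontsevich's theorem for $k=1$, it gives (3).

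The fibre of $B\Aut(F_n)\to B\Out(F_n)$ is a finite graph with Euler characteristic $1-n\ne0$. By the Becker--Gottlieb transfer, $H^*(\Out(F_n);\Q)\to H^*(\Aut(F_n);\Q)$ is injective. This gives (2).
\end{proof}

\begin{remark}
Theorem \ref{main} is only a lower bound. Since $S_6=0$, it does not account for Bartholdi's class in $H^{11}(\Out(F_7);\Q)$. It also says nothing about the top degree for even $n$.
\end{remark}

\end{document}
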